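\documentclass[11pt,a4paper]{article}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\TT}{\mathbb T}
\newcommand{\FF}{\mathbb F}
\newcommand{\E}{\mathbb E}
\newcommand{\nm}[1]{\lVert #1\rVert}
\newcommand{\sm}{\setminus}

\title{Steiner triple systems have almost parallel classes\\ for almost all orders}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that for large $n\equiv1\pmod 6$, every Steiner triple system of order $n$ has a matching covering all but one vertex (an \emph{almost parallel class}), unless $n=2^a-1$ or $n=2\cdot3^a+1$. These are exactly the orders of the two known infinite families of counterexamples. This sharpens Montgomery's theorem on Brouwer's conjecture and disproves a conjecture of Rosa and Colbourn. For large $n$ divisible by $3$, we show that a system with no perfect matching has an approximate homomorphism to the circle group. In particular, there is a perfect matching whenever every three disjoint sets of at least $n/13$ vertices are met by a common triple, which is a deterministic form of Kwan's theorem on random systems. Both results come from an absorption theorem that holds in every large Steiner triple system.
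\end{abstract}

\section{Introduction}

A \emph{Steiner triple system} of order $n$ consists of a set $V$ of $n$ vertices and a family $S$ of $3$-element subsets of $V$, called \emph{triples}, which cover each pair of vertices exactly once. Such systems exist precisely when $n\equiv1,3\pmod6$; see \cite{CR99} for background. A \emph{matching} is a family of disjoint triples. If $n\equiv3\pmod 6$ we may hope for a \emph{perfect matching}, or \emph{parallel class}, which covers every vertex. If $n\equiv1\pmod6$ the best we can hope for is an \emph{almost parallel class}, which covers every vertex but one.

In 1981 Brouwer \cite{Bro81} conjectured that every Steiner triple system has a matching missing at most four vertices. Alon, Kim and Spencer \cite{AKS97} obtained the bound $O(\sqrt n\log^{3/2}n)$, Keevash, Pokrovskiy, Sudakov and Yepremyan \cite{KPSY22} improved it to $O(\log n/\log\log n)$, and Montgomery \cite{Mon23} proved the conjecture for large $n$. So a largest matching has either $\lfloor n/3\rfloor$ or $\lfloor n/3\rfloor-1$ triples, and the remaining problem is to decide which.

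Kwan \cite{Kwa20} proved that almost all Steiner triple systems of a given order attain the larger value. On the other hand, Rosa and Colbourn \cite{RC92} conjectured in 1992 that for \emph{every} $n\equiv1\pmod6$ other than $13$, some system of order $n$ has no almost parallel class. Two infinite families of such systems are known. Wilson (see \cite{RC92}) found one with orders $2^a-1$ for odd $a$, and Bryant and Horsley \cite{BH13} found one with orders $2\cdot3^a+1$. Our main theorem says that there are no other large orders.

\begin{thm}\label{thm:main}
Let $n\equiv1\pmod6$ be sufficiently large. There is a Steiner triple system of order $n$ with no almost parallel class if and only if $n=2^a-1$ or $n=2\cdot3^a+1$ for some integer $a$.
\end{thm}

Thus the Rosa--Colbourn conjecture holds for only $O(\log x)$ of the orders up to $x$. Together with Montgomery's theorem, Theorem~\ref{thm:main} determines the largest matching that can be guaranteed, for all large $n\equiv1\pmod6$. It has $(n-4)/3$ triples for the exceptional orders, and $(n-1)/3$ triples otherwise.

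We use the absorbing method of R\"odl, Ruci\'nski and Szemer\'edi \cite{RRS09}. A set of vertices can only be absorbed if it is an integer combination of triples. We prove a converse: in every Steiner triple system we can discard a few triples so that every set which is a short integer combination of the remaining triples has many small absorbers. This reduces the problem to a question about abelian groups, which we settle by exact counting.

Several ingredients come from earlier work. The use of integer lattices is familiar from the theory of Keevash and Mycroft \cite{KM15}, and M\"uyesser and Pokrovskiy \cite{MP25} absorb zero-sum sets when the group is given in advance. We use Montgomery's resilient templates \cite{Mon19}, and our way of merging leftover vertices is a variant of his ``addition structure'' \cite{Mon23}. We find absorbers by a random walk in an expanding subgraph, an idea taken from work on rainbow Tur\'an problems \cite{JLMY24,Tom24}. None of our proofs uses a result from \cite{Mon23}.

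\subsection{Perfect matchings}

For $n\equiv3\pmod6$, Bryant and Horsley \cite{BH15} constructed infinitely many systems with no perfect matching. In their examples, once a few vertices are deleted, every triple is a solution of $x+y+z=0$ in an abelian group. We show that structure of this kind is unavoidable. Write $\TT=\mathbb R/\ZZ$, and let $|t|_\TT$ be the distance from $t\in\TT$ to zero.

\begin{thm}\label{thm:structure}
Let $n\equiv3\pmod6$ be sufficiently large, and let $S$ be a Steiner triple system of order $n$ with no perfect matching. Then there are a set $Z$ of at most $\log^{15}n$ vertices and a map $\alpha:V\sm Z\to\TT$ such that every triple $\{x,y,z\}$ avoiding $Z$ satisfies $|\alpha(x)+\alpha(y)+\alpha(z)|_\TT\le1/\log n$, and
\[
\Big|\sum_{v\notin Z}e^{2\pi i\alpha(v)}\Big|\le\frac n{\log n}.
\]
\end{thm}

\begin{cor}\label{cor:holes}
Let $n\equiv3\pmod6$ be sufficiently large, and let $S$ be a Steiner triple system of order $n$. If every three disjoint sets of at least $n/13$ vertices are met by a common triple, then $S$ has a perfect matching.
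\end{cor}

Kwan \cite{Kwa20} showed that in almost all systems every vertex set $W$ contains at least $|W|^3/(6n)-o(n^2)$ triples. Exactly $|W|(n-|W|)/2$ triples meet both $W$ and its complement, so a corresponding upper bound follows, and inclusion--exclusion then gives the hypothesis of Corollary~\ref{cor:holes}. So this density condition alone implies the existence part of Kwan's theorem. We do not determine the orders $n\equiv3\pmod6$ for which a system with no perfect matching exists; see Section~\ref{sec:conclusion}.

\subsection{Structure of the paper}

Section~\ref{sec:absorb} contains our general absorption theorem. It depends on a lemma about small absorbers, whose proof is postponed to Section~\ref{sec:core}. In Section~\ref{sec:group} we attach an abelian group to any system with no almost parallel class, and in Section~\ref{sec:count} we deduce Theorem~\ref{thm:main}. Theorem~\ref{thm:structure} and Corollary~\ref{cor:holes} are proved in Section~\ref{sec:pm}. Section~\ref{sec:conclusion} lists some open problems.

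\subsection{Notation}

Throughout, $S$ is a Steiner triple system on a vertex set $V$ of sufficiently large size $n$. Implied constants are absolute, logarithms are natural unless a base is shown, and we omit inessential roundings. We fix
\[
\kappa=\lceil n^{1/10^5}\rceil,\qquad f=n/\kappa^5,\qquad\rho=\kappa^{30}.
\]
The third vertex of the triple containing $x$ and $y$ is $x\circ y$. A \emph{link pair} of $v$ is a pair which forms a triple with $v$; note that the link pairs of $v$ are disjoint. A set is \emph{matchable} if it is the vertex set $V(M)$ of a matching $M$.

We identify vertices and vertex sets with their indicator vectors in $\ZZ^V$. For $\xi\in\ZZ^V$ we write $|\xi|$ for the sum of the absolute values of its coordinates. The \emph{weight} of $\xi$ is the sum of its coordinates modulo $3$. A list of elements of an abelian group is \emph{dissociated} if its subset sums are distinct. If appending $g$ destroys this property, then $g$ is a $\{0,\pm1\}$-combination of the list.

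We use Chernoff's bound, sometimes in the following form. If $\boldsymbol X$ is a sum of independent random variables with values in $[0,b]$, and $x\ge6\E\boldsymbol X$, then $\Pr(\boldsymbol X\ge x)\le2^{-x/b}$.

\section{Matchings via absorbers}\label{sec:absorb}

In this section we show that the existence of a matching with a prescribed large vertex set comes down to a condition on integer vectors.

\begin{defn}[absorbers and norms]
Let $H\subseteq S$ be a hypergraph with vertex set $V_0\subseteq V$. An \emph{absorber} for $W\subseteq V_0$ is a set $X\subseteq V_0\sm W$ such that both $X$ and $X\cup W$ are matchable in $H$. Let $\Lambda\subseteq\ZZ^{V_0}$ be the lattice generated by the triples of $H$. For $\xi\in\Lambda$, the \emph{norm} $\nm\xi$ is the least $r$ such that $\xi=\pm e_1\pm\dots\pm e_r$ with $e_1,\dots,e_r\in H$. For $\xi\notin\Lambda$ we put $\nm\xi=\infty$.
\end{defn}

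The following lemma is proved in Section~\ref{sec:core}.

\begin{lem}\label{lem:core}
We can choose $H$ and $V_0$ with the following properties.
\begin{enumerate}
\item[(a)] $|V\sm V_0|\le n/\kappa$, and each vertex of $V_0$ lies in at least $(1-1/\kappa)n/2$ triples of $H$.
\item[(b)] If $W\subseteq V_0$ and $F\subseteq V$ satisfy $|F|+\nm W\log^6n\le f$, then $W$ has an absorber which avoids $F$ and has at most $\nm W\log^6n$ vertices.
\end{enumerate}
\end{lem}

Except in Section~\ref{sec:core}, we fix such $H$ and $V_0$. Our general theorem is as follows.

\begin{thm}\label{thm:absorb}
Let $F\subseteq V$ with $|F|\le f/4$. There are a matching $M_0\subseteq S$, which avoids $F$ and covers $V\sm(V_0\cup F)$, and a vector $\xi\in\ZZ^{V_0}$ with $|\xi|\le3$, such that the following hold.
\begin{enumerate}
\item[(i)] $\xi+\big(V\sm(F\cup V(M_0))\big)\in\Lambda$. In particular, $\xi$ has weight $|F|-n$.
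\item[(ii)] If $W\subseteq F\cap V_0$ satisfies $|W|\le\rho$ and $\nm{W-\xi}\le\rho^2$, then $(V\sm F)\cup W$ is matchable.
\end{enumerate}
\end{thm}

The proof needs four lemmas. We write $x*y$ for $x\circ y$ when $\{x,y,x\circ y\}\in H$, and leave $x*y$ undefined otherwise. For each $x\in V_0$, the map $y\mapsto x*y$ is injective and is defined for all but $o(n)$ vertices $y$. The same is therefore true of any composition of $O(1)$ such maps.

\begin{lem}\label{lem:add}
Let $\xi\in\ZZ^{V_0}$ have weight $2$. There is an injection $a\mapsto b(a)$, from a set of $(1-o(1))n$ vertices of $V_0$ into $V_0$, such that $\nm{\xi-a-b(a)}=O(|\xi|)$. Consequently, for every $\xi\in\ZZ^{V_0}$ there is $\xi'$ with $|\xi'|\le3$ and $\nm{\xi-\xi'}=O(|\xi|+1)$.
\end{lem}

\begin{proof}
First suppose $\xi=x+x'$. Fix $\{x,y,z\}\in H$, and put $z'=y*a$, $w=x'*z'$ and $b=z*w$. Then
\[
x+x'-a-b=(x+y+z)-(a+y+z')+(x'+z'+w)-(b+z+w),
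\]
which has norm at most $4$.

Next we replace a sum $x_1+\dots+x_5$ of five vertices by a sum of two, with an error of norm $O(1)$. By the first case, we can replace $x_1+x_2$ by $a+b$ where $u=x_3*a$ is defined. We can then replace $b+x_4$ by $a'+b'$ where $u'=x_5*a'$ and $w=u*u'$ are defined. The sum has become $(a+x_3)+(a'+x_5)+b'$, which differs from $w+b'$ by three triples.

For general $\xi$ of weight $2$, replace each term $-x$ by a link pair of $x$ in $H$, and then reduce the number of terms three at a time until two remain. For the last assertion, apply the first to $\xi$, to $-\xi$, or to $\xi-x$ for some $x\in V_0$, according to the weight.
\end{proof}

\begin{lem}\label{lem:nibble}
If $V'\subseteq V_0$ and $|V'|=(1-o(1))n$, then $H[V']$ has a matching missing at most $n^{0.7}$ vertices of $V'$.
\end{lem}

\begin{proof}
Let $n'=|V'|$, and let $A$ be the vertex--triple incidence matrix of $H[V']$. Then $AA^T=\frac{n'}2I+J+E$, where $J$ is the all-ones matrix and each row of $E$ has absolute sum $o(n)$. The inverse of $\frac{n'}2I+J$ is $\frac2{n'}(I-\frac2{3n'}J)$, whose rows have absolute sum $O(1/n)$. So $AA^Tg=\mathbf 1$ has a solution with every entry $(1+o(1))\cdot2/(3n)$. The vector $w=A^Tg$ gives each triple weight $(2+o(1))/n$, and the total at each vertex is exactly $1$.

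Keep each triple $e$ independently with probability $nw_e/4$. By Chernoff's bound, in some outcome all degrees are $n/4\pm n^{0.6}$. Molloy and Reed \cite{MR00} proved that a $3$-uniform hypergraph with maximum degree $\Delta$, in which any two edges share at most one vertex, can be partitioned into $\Delta+O(\Delta^{2/3}\log^4\Delta)$ matchings. The largest of these matchings misses $O(n^{2/3}\log^4n)$ vertices.
\end{proof}

The next lemma is due to Montgomery \cite{Mon19}.

\begin{lem}\label{lem:template}
For all large $h$ there is a bipartite graph with parts $I$ and $J\sqcup J'$, where $|I|=3h$ and $|J|=|J'|=2h$, which has maximum degree at most $100$ and has a perfect matching after the deletion of any $h$ vertices of $J'$.
\end{lem}

Finally we need a way to merge leftover vertices.

\begin{defn}[chains]
Fix $u_0\in V_0$. Write $y'=u_0*y$, and call $\{y,y'\}$ the \emph{couple} of $y$. Let $a_1,\dots,a_t$ be distinct vertices of $V_0\sm\{u_0\}$. Their \emph{chain} starting at $y_0$ is given by $y_i=a_i*y_{i-1}'$ for $1\le i\le t$. It is \emph{proper} if the couples of $y_0,\dots,y_t$ are all defined and are distinct. The sequence $a_1,\dots,a_t$ is \emph{good} if it has at least $n/3$ proper chains.
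\end{defn}

Suppose the couples of a proper chain avoid $a_1,\dots,a_t$. Then the triples $\{a_i,y_{i-1}',y_i\}$ form a matching which covers the $a_i$ and the $t+1$ couples, except for $y_0$ and $y_t'$. Each couple forms a triple with $u_0$, so
\begin{equation}\label{eq:chain}
\nm{a_1+\dots+a_t-(t+1)u_0-y_0-y_t'}\le2t+1.
\end{equation}

\begin{lem}\label{lem:good}
Let $(r,K)$ be $(1,16)$ or $(17,2500)$. Given distinct $a_1,a_3,\dots,a_{2r+1}\in V_0\sm\{u_0\}$ and $K$ further vertices of $V_0\sm\{u_0\}$, we can choose $a_2,a_4,\dots,a_{2r}$ among the latter so that $a_1,\dots,a_{2r+1}$ is good.
\end{lem}

\begin{proof}
Consecutive couples in a chain are distinct, because $a_i\ne u_0$. Fix $y_0$, and choose $a_2,a_4,\dots$ in turn, at random without replacement. Given the earlier choices, each of $y_{2i}$ and $y_{2i+1}$ is an injective partial function of $a_{2i}$. So at most $8i$ choices of $a_{2i}$ put one of them in the couple of one of $y_0,\dots,y_{2i-1}$. The probability that a couple is repeated is thus at most $4r(r+1)/(K-r+1)\le1/2$. For any sequence, only $o(n)$ starting vertices lead to an undefined couple. Hence the expected number of proper chains is at least $n/2-o(n)$.
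\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:absorb}]
Let $p=\kappa^{-70}$, $T=\lceil n^{0.8}\rceil$ and $s=4T-36$. In Steps 1--3 we set aside a set $X\subseteq V_0\sm F$. Each new set is chosen disjoint from $F$ and from all earlier choices. We will use $O(pn)$ absorbers, each for a set of norm $O(\rho^2)$. So $|X|=O(pn\rho^2\log^6n)=o(f)$, and Lemma~\ref{lem:core}(b) always applies.

A \emph{copy} of $x\in V_0$ is a set $Q$ of four vertices with $\nm{Q-x}\le3$. We can find one avoiding any $o(n)$ given vertices: take a link pair $\{a,b\}$ of $x$ in $H$, and let $Q$ consist of a link pair of $a$ and a link pair of $b$, both in $H$.

\medskip\noindent\emph{Step 1: a reservoir.}
Choose disjoint triples $\{u_i\}\cup R_i\in H$ for $0\le i\le2500$, and define couples using $u_0$. Consider a good sequence of length $t\le35$. Each couple occurs in at most $2(t+1)$ of its chains. So it has $\Omega(n)$ proper chains which share no couples and which avoid $F$ and the chosen triples.

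Put each couple avoiding $F$ and the chosen triples into a family $\mathcal R$, independently with probability $p$. By Chernoff's bound and the union bound, there is an outcome with $n^{0.9}\le|\mathcal R|\le pn$ in which every good sequence of length at most $35$ has $\Omega(p^{36}n)\ge n^{0.9}$ proper chains inside $\mathcal R$, no two sharing a couple. Let $Y$ be the vertex set of $\mathcal R$.

\medskip\noindent\emph{Step 2: absorbing the unused couples.}
Apply Lemma~\ref{lem:template} with $h=|\mathcal R|-s$. Identify $\mathcal R$ with a subset of $J'$, and delete the other $h-s$ vertices of $J'$. Assign a new couple to each vertex of $J$, and a copy of $u_0$ to each vertex of $I$. For each remaining edge of the graph, the union of the sets at its ends has norm at most $4$; choose an absorber for it.

Let $X_1$ be the union of $Y$ and the sets chosen in this step. If any $s$ couples of $\mathcal R$ are removed from $X_1$, then what is left is matchable in $H$. Indeed, take a perfect matching of what is left of the graph, use the absorbers of its edges to cover their ends, and cover each other absorber by itself.

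\medskip\noindent\emph{Step 3: absorbing the last vertices.}
Let $\mathcal B$ be the family of sets $\{z\}\cup\bigcup_{i\in D}R_i$, where $z\in Y$ and $D$ is a $17$-element subset of $\{1,\dots,2500\}$. For each $B\in\mathcal B$, fix $y(B)\in Y$ with $\nm{y(B)+B}\le2\rho^2$ if there is such a vertex. Join $y,\tilde y\in Y$ if $\nm{y-\tilde y}\le4\rho^2$, and take a spanning tree of each component of this graph. For each $y\in Y$ choose a link pair $N_y$ in $H$ and a copy $Q_y$. Then choose absorbers for
\begin{itemize}
\item $N_y\cup Q_y$, for each $y\in Y$;
\item $Q_y\cup N_{\tilde y}$, for each ordered pair $(y,\tilde y)$ forming a tree edge;
\item $Q_{y(B)}\cup B$, whenever $y(B)$ is defined.
\end{itemize}
Let $X_2$ be the union of the sets $N_y$, $Q_y$ and these absorbers. It is matchable in $H$.

We claim that $X_2\cup\{y\}\cup B$ is matchable whenever $B\in\mathcal B$ and $y\in Y\sm B$ satisfy $\nm{y+B}\le2\rho^2$. Indeed, $y$ and $y(B)$ are then equal or adjacent, so there is a tree path $y=y_0,y_1,\dots,y_r=y(B)$. Use the triple $\{y\}\cup N_{y}$, and absorb the sets
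\[
Q_{y_0}\cup N_{y_1},\ \dots,\ Q_{y_{r-1}}\cup N_{y_r},\ Q_{y_r}\cup B.
\]
Absorb $N_{\tilde y}\cup Q_{\tilde y}$ for each $\tilde y$ off the path, and cover each other absorber by itself.

Let $X$ be the union of $X_1$, $X_2$ and the $2501$ triples of Step 1. By Step 2, $X+su_0\in\Lambda$.

\medskip\noindent\emph{Step 4: the vector $\xi$.}
Greedily choose $M_0$ by giving each vertex of $V\sm(V_0\cup F)$ a link pair in $V_0\sm(F\cup X)$. Apply Lemma~\ref{lem:nibble} to $V\sm(F\cup X\cup V(M_0))$. After discarding some triples we obtain a matching $M_1\subseteq H$ which misses a set $W_0$ with $T-\rho-3<|W_0|\le T-\rho$. Call the vertices of $W_0$ \emph{holes}.

While there are more than $18$ holes, Lemma~\ref{lem:good} gives a good sequence of three holes. Cover them using a proper chain on four unused couples of $\mathcal R$, and declare its two uncovered vertices to be holes. We call this a \emph{reduction}; it lowers the number of holes by one. We will never use more than $s<n^{0.9}$ couples, so a suitable chain is always available. Also, no hole lies in an unused couple.

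We end with a set $W_1$ of $18$ holes, having used $s_1=4(|W_0|-18)$ couples. Let $\xi_0=(s-s_1)u_0-W_1$. As $|\xi_0|=O(\rho)$, Lemma~\ref{lem:add} gives $\xi$ with $|\xi|\le3$ and $\nm{\xi-\xi_0}=O(\rho)$. By \eqref{eq:chain} we have $W_1\equiv W_0-s_1u_0$ modulo $\Lambda$. Hence $\xi\equiv su_0-W_0\equiv-X-W_0$, which proves (i).

\medskip\noindent\emph{Step 5: absorbing $W$.}
Let $W$ be as in (ii). Comparing weights gives $|W|\equiv s-|W_0|\equiv T-|W_0|\pmod3$. So we can remove $O(\rho)$ triples from $M_1$ and add their vertices to $W$, to get a set $W'$ of size exactly $T-|W_0|$. Declare the vertices of $W'$ to be holes, and perform reductions until $18$ holes remain. By Lemma~\ref{lem:good} we can interleave these holes with $17$ vertices $u_i$, where $i\in D\subseteq\{1,\dots,2500\}$, to form a good sequence. Cover it using a proper chain on $36$ unused couples, leaving two vertices $y,z\in Y$.

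We have now used exactly $4(T-18)+36=s$ couples, so the rest of $X_1$ is matchable. Let $B=\{z\}\cup\bigcup_{i\in D}R_i$. By \eqref{eq:chain}, the vector $y+B$ differs from $W_1+W-(s-s_1)u_0=W-\xi_0$ by a vector of norm $O(\rho)$. Thus $\nm{y+B}\le2\rho^2$, and $X_2\cup\{y\}\cup B$ is matchable. The triples $\{u_i\}\cup R_i$ with $i\notin D$ complete the matching.
\end{proof}

\subsection{Switches}

To apply Theorem~\ref{thm:absorb} we want a set $F$ with many subsets $W$ such that $F\sm W$ is matchable.

\begin{defn}[switches]
A \emph{switch} consists of a triple $e\in S$ and, for each $v\in e\sm V_0$, a link pair $P_v\subseteq V_0$ of $v$, these pairs being disjoint from each other and from $e$. Its two \emph{outputs} are $e\cap V_0$ and $\bigcup_vP_v$, and its \emph{value} is the first output minus the second. A \emph{setting} of a family of vertex-disjoint switches is a union of one output from each.
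\end{defn}

A switch has at most $9$ vertices, and its value $d\in\ZZ^{V_0}$ has weight $0$ and $|d|\le6$. If $F$ is the vertex set of a family of disjoint switches and $W$ is a setting, then $F\sm W$ is matchable. As vectors, the settings form a translate of the set of subset sums of the values.

We record two more observations, for any set $Z$ of $o(n)$ vertices. Every triple avoiding $Z$ extends to a switch avoiding $Z$. And if $P,P'\subseteq V_0\sm Z$ are distinct link pairs of some $v\notin V_0\cup Z$, then $P-P'$ is the value of a switch avoiding $Z$.

\section{Finding absorbers with random walks}\label{sec:core}

In this section we prove Lemma~\ref{lem:core}. It turns out that we only need absorbers for sets of one particular shape.

\begin{defn}[suns]
A \emph{sun} consists of a triple $\{x_1,x_2,x_3\}\in S$, its \emph{centre}, and three disjoint triples $\{x_i,a_i,b_i\}\in S$, its \emph{rays}. Its \emph{rim} is $\{a_1,a_2,a_3,b_1,b_2,b_3\}$. A rim is \emph{robust} in a hypergraph $H\subseteq S$ if, for every set $F$ of at most $f$ vertices, it has an absorber in $H$ which avoids $F$ and has at most $\log^5n$ vertices.
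\end{defn}

\begin{lem}\label{lem:suns}
Every family $\mathcal N$ of at least $n^5/\kappa^4$ suns has a nonempty subfamily $\mathcal N'$ such that the rim of each sun in $\mathcal N'$ is robust in the union of the suns in $\mathcal N'$.
\end{lem}

\begin{proof}
Form a bipartite graph whose parts are two copies of $V^3$; we call its vertices \emph{states}. Label each sun of $\mathcal N$ as in the definition, and join $(a_1,a_2,a_3)$ on the left to $(b_1,b_2,b_3)$ on the right. An edge determines its sun, since $x_i=a_i\circ b_i$.

We first pass to an expander. Let $\gamma=1/\log(2n^3)$, and choose a nonempty set $U$ of states maximising $e(U)/|U|^{1+\gamma}$, where $e(U)$ is the number of edges inside $U$. Let $\mathcal N'$ consist of the suns of these edges; from now on we work in the graph induced on $U$. Comparing $U$ with the whole graph, and with $U$ minus one state, shows that every degree is at least $e(U)/|U|\ge n^2/(6\kappa^4)$.

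If $U'\subseteq U$ has size $w|U|$ with $0<w\le1/2$, then $e(U')\le2^{-\gamma}we(U)$ and $e(U\sm U')\le(1-w)e(U)$. So at least $(\gamma/2)we(U)\ge(\gamma/2)e(U')$ edges leave $U'$, and the conductance is at least $\gamma/5$. By Cheeger's inequality \cite{SJ89}, the second eigenvalue of the simple random walk is at most $1-\gamma^2/50$. The spectrum is symmetric because the graph is bipartite. Hence a walk of any given length at least $t=\lceil\log^4n\rceil$, from any state, ends at each state $C$ on the appropriate side with probability
\begin{equation}\label{eq:mix}
(1+o(1))\deg(C)/e(U).
\end{equation}

Each step of the walk produces a new centre and a new state. Consider a vertex $y\in V$. If $y$ is in the current state, it is in neither. Otherwise, requiring $y$ to be a specified coordinate of the new centre or state determines one coordinate of the centre, which leaves at most $n$ possible steps. So, whatever the history,
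\begin{equation}\label{eq:spread}
\Pr(y\text{ lies in the new centre or state})\le36\kappa^4/n.
\end{equation}

Now fix an edge $AB$ and a set $F$ with $|F|\le f$. Let $\ell=6t+1$, and consider the walk $A=A_0,A_1,\dots,A_\ell$ conditioned on $A_\ell=B$. Let $e_i$ be the centre at step $i$. We claim that with probability $1-o(1)$ the $3$-element sets
\begin{equation}\label{eq:list}
A_0,e_1,A_1,\dots,e_\ell,A_\ell
\end{equation}
are pairwise disjoint and, apart from $A_0$ and $A_\ell$, avoid $F$.

Given one or two places in the list \eqref{eq:list}, there are $t$ consecutive steps, say from $A_r$ to $A_{r+t}$, that involve none of them. By \eqref{eq:mix} and reversibility, any outcome of $(A_0,\dots,A_r)$ and $(A_\ell,\dots,A_{r+t})$ has $1+o(1)$ times the probability it would have for two independent unconditioned walks from $A$ and from $B$. Expose these two walks one step at a time. By \eqref{eq:spread}, two given sets in the list meet with probability $O(\kappa^4/n)$, and a given set other than $A_0,A_\ell$ meets $F$ with probability $O(f\kappa^4/n)$. The claim follows, since $(\ell^2+\ell f)\kappa^4/n=o(1)$.

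Fix an outcome as in the claim, and let $X$ be the union of the sets in \eqref{eq:list} other than $A_0$ and $A_\ell$. The rays of the even steps and the centres of the odd steps form a matching with vertex set $X$. The rays of the odd steps and the centres of the even steps form a matching with vertex set $X\cup A\cup B$. Finally, $|X|\le6\ell\le\log^5n$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:core}]
Start with $H=S$ and $V_0=V$, and perform the following operations for as long as possible.
\begin{enumerate}
\item If a vertex has degree less than $(1-1/\kappa)n/2$ in $H$, delete it and its triples.
\item If a triple is the centre of at least $n^3/\kappa$ suns in $H$ whose rims are not robust in $H$, record these suns and delete the triple.
\end{enumerate}
Suppose the second operation is performed at least $n^2/\kappa^3$ times. Apply Lemma~\ref{lem:suns} to the recorded suns, and consider a sun of $\mathcal N'$ that was recorded earliest. At that moment every sun of $\mathcal N'$ was still in $H$, so its rim was robust. This is a contradiction.

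Suppose next that at least $k=\lceil20n/\kappa^2\rceil$ vertices are deleted. Each of the first $k$ had lost at most $k$ triples to the first operation, and so at least $n/(3\kappa)$ to the second. Thus $kn/(3\kappa)\le3n^2/\kappa^3$, which is false. This proves (a).

For (b), write $W=\pm e_1\pm\dots\pm e_r$ with $r=\nm W$. A \emph{slot} at $v$ is an occurrence of $v$ in one of these terms, and it carries the sign of that term. At each vertex, arrange the slots in groups of two with opposite signs, except that at each $v\in W$ one positive slot forms a group by itself. To each group at $v$ we will assign a link pair of $v$ in $H$. These pairs will be disjoint from each other, from $F$ and from all the $e_i$. The pairs at the three slots of $e_i$ then form the rim of a sun with centre $e_i$. We want all $r$ rims to be robust.

If the pairs were chosen independently and uniformly, a given term would receive a sun with a non-robust rim with probability at most $9/\kappa$. Instead fix the pairs one at a time, and keep track of these probabilities conditional on the pairs fixed so far. Each choice affects at most two terms. By Markov's inequality, at least $4/5$ of the choices multiply neither probability by more than $10$. Only $o(n)$ choices violate disjointness, so a suitable choice exists. In the end each conditional probability is at most $9000/\kappa<1$, and hence is zero.

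Now greedily choose disjoint absorbers for the $r$ rims, avoiding $F$, $W$ and all the pairs. Let $X$ be the union of the pairs and the absorbers, so that $|X|\le r\log^6n$. The rims of the positive terms partition the union of the pairs, so $X$ is matchable. The rims of the negative terms partition the union of the pairs assigned to groups of size two. The remaining pairs form triples with the vertices of $W$, so $X\cup W$ is matchable too.
\end{proof}

\section{From matchings to abelian groups}\label{sec:group}

Throughout this section $n\equiv1\pmod6$ and $S$ has no almost parallel class. We prove the following proposition, in which $\beta(U)$ denotes $\sum_{v\in U}\beta(v)$.

\begin{prop}\label{prop:group}
There are a finite abelian group $\Gamma$, a subgroup $G$ of index $3$, a coset $A\ne G$ of $G$, a set $Z$ of $k$ vertices with $\kappa\le k\le n^{1/1000}$, and a map $\beta:V\sm Z\to A$, with the following properties.
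\begin{enumerate}
\item[(a)] $|G|\ge n/k$, and $\beta$ takes more than $|G|/2$ values.
\item[(b)] $\beta(e)=0$ for every triple $e\in S$ avoiding $Z$.
\item[(c)] If $U\supseteq Z$ and $|U|\le3k+1$, and $U$ minus one vertex is matchable, then $\beta(V\sm U)\ne0$.
\end{enumerate}
\end{prop}

The point is that we are free to choose the uncovered vertex. The next two lemmas exploit this freedom.

\begin{lem}\label{lem:hit}
Consider at most $n^4$ subfamilies of $S$, each with at least $\kappa^6n$ triples. Their union contains a matching of size at most $f/24$ which includes a triple from each family.
\end{lem}

\begin{proof}
Sample $t=\lfloor f/24\rfloor$ triples of $S$ independently and uniformly. Keep a sample if it belongs to one of the families and is disjoint from all earlier samples. Fix a family $\mathcal P$. A sample meets at most $3n/2$ members of $\mathcal P$, and at most $9|\mathcal P|/n$ in expectation. By Chernoff's bound, the probability that the samples meet half the members of $\mathcal P$ is at most $2^{-\kappa^6/3}$. Until that happens, each sample is a kept member of $\mathcal P$ with probability at least $3\kappa^6/n$. So $\mathcal P$ is missed with probability $e^{-\Omega(\kappa)}$, and the union bound finishes the proof.
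\end{proof}

Say that a pair of vertices is \emph{clear of} a set $F$ if the triple of $S$ containing it avoids $F$. At most $3n|F|/2$ pairs are not clear of $F$.

\begin{lem}\label{lem:criterion}
Let $F_0$ be the vertex set of a (possibly empty) family of disjoint switches, with $|F_0|\le\rho-2$. There is $\xi\in\ZZ^{V_0}$ of weight $|F_0|+2$, with $|\xi|\le3$, such that fewer than $3\kappa^6n$ pairs $P\subseteq V_0$ are clear of $F_0$ and satisfy $\nm{W+P-\xi}\le\rho^2$ for some setting $W$.
\end{lem}

\begin{proof}
Suppose not. By Lemma~\ref{lem:hit} there is a matching $M$ of size at most $f/24$, avoiding $F_0$, such that for every $\xi$ of this kind some triple of $M$ contains a pair $P$ as in the statement. Apply Theorem~\ref{thm:absorb} with $F=F_0\cup V(M)$. The resulting vector $\xi$ has weight $|F_0|+2$; take the corresponding $P$ and $W$. Then $(V\sm F)\cup W\cup P$ and $F_0\sm W$ are matchable. Adding the triples of $M$ other than the one containing $P$ gives an almost parallel class.
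\end{proof}

Let $\alpha:\ZZ^{V_0}\to\ZZ^{V_0}/\Lambda$ be the quotient map, and let $\Gamma_i$ be the image of the set of vectors of weight $i$. The quotient is finite by Lemma~\ref{lem:add}. We now show that norms can be replaced by this group.

\begin{lem}\label{lem:gap}
Every $\zeta\in\Lambda$ satisfies $\nm\zeta\le\rho+O(|\zeta|+1)$.
\end{lem}

\begin{proof}
We claim that for some $r$ with $\log^2n\le r\le\rho$, no vector $\zeta$ with $|\zeta|\le12$ has $r<\nm\zeta\le3r$. If not, choose such a vector $\zeta_i$ for each $r_i=9^i\log^2n\le\rho$, where $i\ge0$. These vectors have at least $(\rho/\log^2n)^{\log_92}\ge\kappa^9$ subset sums. Each subset sum $\sigma$ has $\nm\sigma\le4\rho$ and $|\sigma|=O(\log n)$. Considering the largest index where two subsets differ, we see that any two of the sums differ by a vector of norm more than $\frac12\log^2n$.

Let $\xi$ have weight $2$ and $|\xi|\le3$. For each $\sigma$, Lemma~\ref{lem:add} gives at least $n/2$ ordered pairs $(a,b)$ with $\nm{\xi+\sigma-a-b}=O(\log n)$. Different sums $\sigma$ give different pairs, and at most $n$ pairs have $a=b$. So more than $3\kappa^6n$ pairs $P$ satisfy $\nm{P-\xi}\le\rho^2$. This contradicts Lemma~\ref{lem:criterion} with $F_0=\varnothing$, and proves the claim.

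Among vectors with $|\zeta|\le6$, put $\zeta\sim\zeta'$ if $\nm{\zeta-\zeta'}\le r$. By the claim this is an equivalence relation, and by Lemma~\ref{lem:add} each class contains a vector with $|\zeta|\le3$. Add classes by adding such representatives. By the claim, this operation is well defined and associative, so the classes form an abelian group.

Let $\pi$ be the homomorphism from $\ZZ^{V_0}$ that sends each vertex to its class. It sends each $\zeta$ with $|\zeta|\le3$ to its class. In particular it vanishes on the triples of $H$, and hence on $\Lambda$. So every $\zeta\in\Lambda$ with $|\zeta|\le3$ has norm at most $r$. The general case follows from Lemma~\ref{lem:add}.
\end{proof}

Thus the norm condition in Theorem~\ref{thm:absorb}(ii) just says that $\alpha(W)=\alpha(\xi)$, and the one in Lemma~\ref{lem:criterion} says that $\alpha(P)=\alpha(\xi)-\alpha(W)$.

\begin{proof}[Proof of Proposition~\ref{prop:group}]
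For $l\in\Gamma_1$, let $n_l$ be the number of $v\in V_0$ with $\alpha(v)=l$. By Lemma~\ref{lem:add}, for each $g\in\Gamma_2$ we have $\sum_l\min(n_l,n_{g-l})=(1-o(1))n$. Averaging over $g$ gives
\begin{equation}\label{eq:equi}
\sum_{l\in\Gamma_1}\big|n_l-n/|\Gamma_0|\big|=o(n).
\end{equation}
Also $\sum_ln_ln_{g-l}\ge(1-o(1))\max(n,n^2/|\Gamma_0|)$, by the Cauchy--Schwarz inequality. So for any $X\subseteq\Gamma_2$, the number of pairs $P\subseteq V_0$ with $\alpha(P)\in X$ is at least
\begin{equation}\label{eq:pairs}
\tfrac13|X|\max(n,n^2/|\Gamma_0|)-n.
\end{equation}
Lemma~\ref{lem:criterion} with $F_0=\varnothing$ now gives $|\Gamma_0|\ge n/\kappa^7$.

The \emph{effect} of a switch with value $d$ is $\alpha(d)\in\Gamma_0$. Call $g\in\Gamma_0$ \emph{common} if it is the effect of each of $\kappa^{17}$ disjoint switches. Let $K_0$ be the subgroup generated by the common elements.

\medskip\noindent\emph{The group $K_0$ is small.}
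Suppose $|K_0|\ge\kappa^8$. A nonempty proper subset of $K_0$ cannot be invariant under translation by every common element. So we can greedily choose a list of at most $\kappa^8$ common elements whose subset sums include a set $X$ of size $\kappa^8$. For each entry of the list, independently choose one of its $\kappa^{17}$ disjoint switches at random. With probability $1-o(1)$ the chosen switches are disjoint. Let $F_0$ be their vertex set.

For each translate of $-X$ in $\Gamma_2$, use \eqref{eq:pairs} to fix $\kappa^8n/4$ pairs $P$ with $\alpha(P)$ in that translate. For each chosen switch, the number of these pairs that are not clear of it is at most $14n$, and has expectation at most $n/\kappa^9$. By Chernoff's bound and a union bound over the $O(n^3)$ translates, with probability $1-o(1)$ every translate has $\kappa^8n/8$ pairs clear of $F_0$. This contradicts Lemma~\ref{lem:criterion}. So $|K_0|<\kappa^8$.

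\medskip\noindent\emph{Few disjoint switches have effects outside $K_0$.}
Suppose there are $\kappa^{29}$ such switches. They have at least $\kappa^{12}$ distinct effects, so some $s=\lceil\log_3\kappa^{12}\rceil$ of them have dissociated effects. For this family $|F_0|=O(\log n)$, while $\alpha(W)$ takes $2^s\ge\kappa^{7.5}$ values as $W$ ranges over the settings. By \eqref{eq:pairs}, this again contradicts Lemma~\ref{lem:criterion}.

\medskip\noindent\emph{Choosing $Z$.}
For $F\subseteq V$, let $K(F)$ be the group generated by the effects of the switches avoiding $F$. Take a maximal family of disjoint switches with effects outside $K_0$, and extend its vertex set to a set $Z$ of size $\kappa^{30}$. Then $K(Z)\subseteq K_0$. While there is $F\supseteq Z$ with $|F|\le10|Z|$ and $K(F)\ne K(Z)$, replace $Z$ by $F$. Each replacement at least halves $|K(Z)|$, so there are at most $8\log_2\kappa$ replacements. In the end $k=|Z|$ satisfies $\kappa^{30}\le k\le\kappa^{57}\le n^{1/1000}$.

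Let $K=K(Z)$. Let $\Gamma$, $G$ and $A$ be the images of $\ZZ^{V_0}/\Lambda$, $\Gamma_0$ and $\Gamma_1$ modulo $K$. For $v\in V_0\sm Z$ put $\beta(v)=\alpha(v)+K$. For $v\notin V_0\cup Z$ put $\beta(v)=-\beta(P)$, where $P\subseteq V_0\sm Z$ is a link pair of $v$. By the observations at the end of Section~\ref{sec:absorb}, this does not depend on $P$, and (b) holds. We have $|G|\ge n/\kappa^{15}$, and the rest of (a) follows from \eqref{eq:equi}.

Finally, suppose $U$ violates (c). By the choice of $Z$, we can greedily choose at most $|K|$ disjoint switches avoiding $U$ such that the subset sums of their effects make up all of $K$. Let $F_0$ be their vertex set, and apply Theorem~\ref{thm:absorb} with $F=U\cup F_0$. By Theorem~\ref{thm:absorb}(i) and (b), for any setting $W$ we have
\[
\alpha(\xi)+K=-\beta(V\sm F)=\beta(F_0)=\beta(W).
\]
So some setting has $\alpha(W)=\alpha(\xi)$. Then $(V\sm F)\cup W$ is matchable, and hence so is $V\sm U$. This gives an almost parallel class, a contradiction.
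\end{proof}

\section{The exceptional orders}\label{sec:count}

In this section we prove Theorem~\ref{thm:main}. We first recall the two constructions, which give the ``if'' direction.

Wilson's system has vertex set $\FF_2^a\sm\{0\}$, and its triples are the $3$-sets with sum zero. All the vertices sum to zero, so the vertex missed by an almost parallel class would have to be $0$.

The system of Bryant and Horsley has vertex set $(\FF_3^a\times\FF_2)\cup\{\infty\}$. Its triples are the zero-sum $3$-subsets of $\FF_3^a\times\FF_2$ and the sets $\{\infty,(x,0),(x,1)\}$. The elements of the group sum to $(0,1)$, so an almost parallel class must use some triple $\{\infty,(x,0),(x,1)\}$. But then the missed vertex would have to be $(x,0)$.

For the other direction, let $S$ have no almost parallel class, and adopt the notation of Proposition~\ref{prop:group}. Call the vertices of $Z$ \emph{special} and the others \emph{ordinary}. Call $\beta(v)$ the \emph{label} of $v$. For $l\in A$, let $V_l$ be the set of ordinary vertices with label $l$, and let $q_l=|V_l|$. Put
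\[
m=|G|,\qquad t=|\{g\in G:2g=0\}|,\qquad B=\{-2l:l\in A\}.
\]
Then $B\subseteq A$ is a coset of $2G$, of size $m/t$.

The \emph{position} of a pair $P$ of ordinary vertices is $-\beta(P)\in A$. If the third vertex of its triple is ordinary, then the position is the label of that vertex. For special $v$, let $N_v(l)$ be the number of link pairs of $v$ which consist of ordinary vertices and have position $l$. We call $l$ a \emph{position of $v$} if $N_v(l)>0$. Note that $n/2-k-1\le\sum_lN_v(l)\le n/2$. Let $N(l)=\sum_{v\in Z}N_v(l)$.

\begin{lem}\label{lem:count}
There are integers $q\ge1$ and $j$ with $n=qm+j$, such that the numbers $\varepsilon_l=q_l-q$ satisfy $\sum_l|\varepsilon_l|=O(k)$ and
\begin{equation}\label{eq:count}
2N(l)+\varepsilon_ln=q\big(j+1-t\mathbf 1_B(l)\big)+r(l),
\end{equation}
where the $r(l)$ are integers with $\sum_l|r(l)|=O(k^2)$. Moreover, if $q_l=q_{-2l}=q$ and $N(l)=0$, then $3l=0$.
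\end{lem}

\begin{proof}
For ordinary $x$, the map $y\mapsto x\circ y$ is an involution on all but $O(k)$ of the ordinary vertices, and it changes the label $l$ to $-\beta(x)-l$. By Proposition~\ref{prop:group}(a), every $g\in G$ is a difference of two labels. Composing two involutions, we get $\sum_l|q_l-q_{l+g}|=O(k)$. Averaging over $g$, there is $l_0$ with $\sum_l|q_l-q_{l_0}|=O(k)$. Put $q=q_{l_0}$ and $j=n-qm$. Then $\sum_l\varepsilon_l=j-k$, so $j=O(k)$ and $q\ge1$.

The number of ordered pairs of distinct ordinary vertices with position $l$ is
\[
\sum_{g\in A}q_gq_{-l-g}-\sum_{g:-2g=l}q_g
=mq^2+2q(j-k)-qt\mathbf 1_B(l)+\sum_{g\in A}\varepsilon_g\varepsilon_{-l-g}-\sum_{g:-2g=l}\varepsilon_g.
\]
Now count these pairs according to their third vertex. If an ordinary vertex $v$ lies in $b_v$ triples with two special vertices, then it accounts for $n-1-2k+2b_v$ ordered pairs. So the same number equals
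\[
2N(l)+(q+\varepsilon_l)(n-1-2k)+2\sum_{v\in V_l}b_v.
\]
Since $\sum_vb_v\le k^2$, comparing the two expressions gives \eqref{eq:count}.

Finally, suppose $q_l=q_{-2l}=q$ and $3l\ne0$. Fix $x\in V_l$. The $q$ pairs $\{x,z\}$ with $z\in V_{-2l}$ have position $l$ and have distinct third vertices. These cannot all lie in $V_l\sm\{x\}$, so one is special and $N(l)>0$.
\end{proof}

\begin{lem}\label{lem:onerich}
At most one special vertex has more than $k^2$ positions.
\end{lem}

\begin{proof}
Suppose $u$ and $u'$ both do. Greedily give the other special vertices disjoint link pairs of ordinary vertices, and let $U_0$ be the union of $Z$ and these pairs. For each of $u$ and $u'$, list $s=\lfloor k^2/2\rfloor$ link pairs which avoid $U_0$ and have distinct positions. For $P$ and $P'$ from the two lists, let
\[
\tau=\beta(V\sm U_0)-\beta(P)-\beta(P').
\]
This lies in $A$, because $n\equiv1\pmod3$.

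For fixed $P$, the label $\tau$ is an injective function of $P'$. So there are only $O(k)$ choices of $P'$ such that $P'$ meets $P$, or $V_\tau$ is empty, or $V_\tau$ meets $U_0\cup P$. Similarly, for fixed $P'$ there are at most two choices of $P$ such that $V_\tau$ meets $P'$. In total this excludes $O(ks)<s^2$ choices. Hence there are disjoint $P,P'$ and a vertex $v\in V_\tau$ outside $U_0\cup P\cup P'$. Now $U=U_0\cup P\cup P'\cup\{v\}$ contradicts Proposition~\ref{prop:group}(c).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\infty$ be a special vertex with the most positions. Call $l\in A$ \emph{typical} if $\varepsilon_l=r(l)=0$ and $l$ is not a position of any other special vertex. All but $O(k^3)=o(m)$ labels are typical, and for typical $l$ we have
\begin{equation}\label{eq:typical}
2N_\infty(l)=2N(l)=q\big(j+1-t\mathbf 1_B(l)\big).
\end{equation}
If $t=1$ then $B=A$, so $j\ge0$. If $t\ge2$ then some typical label lies outside $B$, so $j\ge-1$. In this case $j\ne0$, because $m$ is even and $n$ is odd. This leaves three cases.

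\medskip\noindent\emph{Case 1: $t=1$ and $j=0$.}
Here $N(l)=0$ for typical $l$, and $l\mapsto-2l$ permutes $A$. By the last part of Lemma~\ref{lem:count}, $3l=0$ for more than half of all $l\in A$. So $3G=0$, and $m$ is a power of $3$. But then $3$ divides $n=qm$, a contradiction.

\medskip\noindent\emph{Case 2: $t\ge2$ and $j=-1$.}
By \eqref{eq:typical}, no element of $B$ is typical, and no position of a special vertex is typical. So there are only $O(k^3)$ labels of either kind. Define a bipartite graph between $V$ and $A$ by joining each ordinary vertex to its label, and each special vertex $v$ to all $l$ with $N_v(l)\ge3k$.

Let $Q\subseteq V$ have neighbourhood $L$. Each special $v\in Q$ satisfies $\sum_{l\in L}N_v(l)\ge n/2-O(k^4)$. Since $qt=(n+1)/|B|$, equation \eqref{eq:count} gives
\[
|Q|\le\sum_{l\in L}\Big(q_l+\frac{2N(l)}n\Big)+O\Big(\frac{k^5}n\Big)\le q|L|-\frac{|L\cap B|}{|B|}+O\Big(\frac{k^5}n\Big).
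\]
The error term is $o(1/|B|)$. So $|Q|\le q|L|$, and the inequality is strict if $L$ meets $B$.

Fix any $l_0\in B$. By Hall's theorem we can extend $\beta$ to all of $V$, along edges of our graph, so that $l_0$ is used at most $q-1$ times and every other label at most $q$ times. As $n=qm-1$, all these bounds are attained. Thus $\tau=\beta(V)\in A$ is equal to $q\sum_{l\in A}l-l_0$.

Suppose some vertex $v$ has label $\tau$. Greedily give each special vertex $u\ne v$ a link pair with position $\beta(u)$, so that these pairs are disjoint and avoid $v$. Their union with $Z\cup\{v\}$ contradicts Proposition~\ref{prop:group}(c).

So no vertex has label $\tau$, which means that $q=1$ and $\tau=l_0$. That is, $2l_0=\sum_{l\in A}l$. This holds for every $l_0$ in the coset $B$ of $2G$, so $4G=0$. Therefore $n+1=m$ is a power of $2$.

\medskip\noindent\emph{Case 3: $j\ge1$.}
Each special vertex $u\ne\infty$ has at most $k^2$ positions, so we can choose $\beta(u)$ with $N_u(\beta(u))\ge3k$. Let $\sigma=\beta(V\sm\{\infty\})\in G$. We claim that every link pair $P$ of $\infty$ with position $l$ contains $V_{\sigma+l}$. Suppose instead that $v\in V_{\sigma+l}\sm P$. Greedily give each special $u\ne\infty$ a link pair with position $\beta(u)$, so that these pairs are disjoint and avoid $P\cup\{v\}$. Their union $U$ with $Z\cup P\cup\{v\}$ has $\beta(V\sm U)=\sigma-\beta(P)-\beta(v)=0$, contradicting Proposition~\ref{prop:group}(c).

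Discarding $O(k)$ more labels, we may assume that $q_{\sigma+l}=q$ for typical $l$. Link pairs of $\infty$ are disjoint, so for typical $l$ we have $N_\infty(l)\le1$. If equality holds for some typical $l$ then $q\le2$.

Suppose $t=1$. Then \eqref{eq:typical} gives $N_\infty(l)=1$ for all typical $l$, and $qj=2$. As $\sum_lN_\infty(l)\le n/2$, we must have $q=2$ and $j=1$. For typical $l$, the link pair with position $l$ is then exactly $V_{\sigma+l}$, so $l=-2(\sigma+l)$. Thus $3l$ is constant on more than half of $A$, and $3G=0$. Hence $n=2m+1=2\cdot3^a+1$ for some $a$.

Suppose $t\ge2$. Applying \eqref{eq:typical} to typical $l\notin B$ gives $N_\infty(l)=1$ and $q=j=1$. One vertex of the link pair with position $l$ has label $\sigma+l$, so the other has label $-\sigma-2l$. These other vertices are distinct. Since $\sum_l|q_l-1|=O(k)$, the map $l\mapsto2l$ takes at least $m-m/t-O(k^3)$ values on $A\sm B$. It takes at most $m/t$ values, so $t=2$.

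Now $A\sm B$ is a coset of $2G$ of size $m/2$, on which doubling takes more than $m/4$ values. So $2G$ has odd order, and $l\mapsto-2l$ permutes $B$. By \eqref{eq:typical}, $N(l)=0$ for typical $l\in B$. By the last part of Lemma~\ref{lem:count}, $3l=0$ for more than half of all $l\in B$. So $|2G|=m/2$ is a power of $3$, and $n=m+1=2\cdot3^a+1$ for some $a$.
\end{proof}

\section{Systems without perfect matchings}\label{sec:pm}

In this section we prove Theorem~\ref{thm:structure} and Corollary~\ref{cor:holes}. There is now no uncovered vertex to choose, so we cannot argue as in Lemma~\ref{lem:gap}. Instead we approximate $\ZZ^{V_0}$ by a lattice of logarithmic dimension, and use Fourier analysis.

\begin{proof}[Proof of Theorem~\ref{thm:structure}]
Let $L=\log^2n$. Choose a maximal list $v_1,\dots,v_N\in V_0$ such that every nontrivial $\{0,\pm1\}$-combination of it has norm greater than $L$. Then $N<4\log_2n$. Indeed, by Lemma~\ref{lem:add}, each subset sum of $\lceil4\log_2n\rceil$ vertices is within norm $O(\log n)$ of one of $O(n^3)$ vectors, so two such sums are within norm $O(\log n)$ of each other.

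By maximality, each $v\in V_0$ has a vector $\phi(v)\in\{0,\pm1\}^N$ with $\nm{v-\sum_i\phi_i(v)v_i}\le L$. Extend $\phi$ linearly to $\ZZ^{V_0}$. Then
\begin{equation}\label{eq:phi}
\phi(\zeta)=0\quad\text{implies}\quad\nm\zeta\le L|\zeta|.
\end{equation}
Call $\phi(d)$ the \emph{type} of a switch with value $d$. A dissociated list of $s$ types satisfies $2^s\le(12s+1)^N$, so $s\le L$.

Let $r=\log^{10}n$. We choose $2rL$ \emph{layers} in turn. Each is a maximal family of disjoint switches which have dissociated types and avoid the earlier layers. Let $Z$ be the vertex set of all the layers, so $|Z|\le18rL^2\le\log^{15}n$. Let $D$ be the set of types of switches avoiding $Z$, and let $E$ be a maximal dissociated subset of $D$.

By maximality, each $g\in E$ is a $\{0,\pm1\}$-combination of the types in any one layer. So each layer has two settings whose images under $\phi$ differ by $g$. Devote $2r$ layers to each $g\in E$. We obtain a setting $W_*$ of the whole family of switches such that every element of
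\[
\mathcal P=\Big\{\sum_{g\in E}y_gg:\ y_g\in\ZZ,\ |y_g|\le r\Big\}
\]
equals $\phi(W-W_*)$ for some setting $W$.

Apply Theorem~\ref{thm:absorb} with $F=Z$. Since $3\mid n$, the vector $\xi-W_*$ has weight $0$. By Lemma~\ref{lem:add} there is a sum $\zeta$ of three vertices of $V_0\sm Z$ with $\nm{\xi-W_*-\zeta}=O(\log^{15}n)$. If $\phi(\zeta)\in\mathcal P$, then by \eqref{eq:phi} some setting $W$ has $\nm{W-\xi}\le\rho^2$, and $S$ has a perfect matching. So $\phi(\zeta)\notin\mathcal P$.

Let $\boldsymbol x=\sum_{g\in E}\boldsymbol y_gg$, where the variables $\boldsymbol y_g+r$ are independent and have distribution $\operatorname{Bin}(2r,1/2)$. For $x\in\ZZ^N$, Fourier inversion gives
\[
\Pr(\boldsymbol x=x)=\int_{\TT^N}\psi(\theta)\cos(2\pi\theta\cdot x)\,d\theta,\qquad\psi(\theta)=\prod_{g\in E}\cos^{2r}(\pi\theta\cdot g).
\]
As $\psi\ge0$, the most likely value is $0$, so $\Pr(\boldsymbol x=0)\ge(2r+1)^{-L}$. On the other hand, $\Pr(\boldsymbol x=\phi(\zeta))=0$. Therefore
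\[
\int_{\TT^N}\psi(\theta)\big(\tfrac12-\cos(2\pi\theta\cdot\phi(\zeta))\big)\,d\theta\ge\tfrac12(2r+1)^{-L}.
\]
So there is $\theta$ with $\cos(2\pi\theta\cdot\phi(\zeta))<1/2$ and $\psi(\theta)\ge\frac13(2r+1)^{-L}$. Since $\cos^2(\pi t)\le\exp(-|t|_\TT^2)$, we get $\sum_{g\in E}|\theta\cdot g|_\TT^2=O(L\log r/r)$. By the Cauchy--Schwarz inequality, $\sum_{g\in E}|\theta\cdot g|_\TT\le1/\log^2n$. Hence $|\theta\cdot g|_\TT\le1/\log^2n$ for every $g\in D$.

For $v\in V_0\sm Z$ put $\alpha(v)=\theta\cdot\phi(v)$. For $v\notin V_0\cup Z$ put $\alpha(v)=-\alpha(P)$, where $P\subseteq V_0\sm Z$ is some link pair of $v$. A different choice of $P$ would change $\alpha(v)$ by at most $1/\log^2n$. Every triple $e$ avoiding $Z$ extends to a switch avoiding $Z$, so $|\alpha(e)|_\TT\le4/\log^2n$.

Finally, let $\chi=e^{2\pi i\alpha}$, and let $\mu$ be the mean of $\chi$ on $V\sm Z$. Fix $x\notin Z$. For all but $|Z|+1$ vertices $y\notin Z$ we have $\chi(x)\chi(y)=\overline{\chi(x\circ y)}+O(1/\log^2n)$. Averaging over $y$ gives $\chi(x)\mu=\bar\mu+O(1/\log^2n)$. If $|\mu|\ge1/\log n$, then $\chi$ is uniformly within $o(1)$ of the constant $\omega=\bar\mu/\mu$. Considering any triple avoiding $Z$ gives $\omega^3=1+o(1)$. Then $\cos(2\pi\theta\cdot\phi(\zeta))=1-o(1)$, a contradiction. So $|\mu|<1/\log n$.
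\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:holes}]
Suppose there is no perfect matching, and take $Z$ and $\alpha$ from Theorem~\ref{thm:structure}. There are disjoint sets $A_1,A_2\subseteq V\sm Z$ of size $\lceil n/13\rceil$ which $\alpha$ maps into a single arc of length $1/6$. If a triple avoids $Z$ and meets $A_1$ and $A_2$, then $\alpha$ maps its third vertex into a fixed arc $J$ of length $1/3+o(1)$.

Let $c$ be the midpoint of $J$. The function $\cos(2\pi(\alpha(v)-c))$ has mean $o(1)$, and is at least $1/2-o(1)$ when $\alpha(v)\in J$. So at least $(1/3-o(1))n$ vertices $v\notin Z$ have $\alpha(v)\notin J$. Among these choose a set $A_3$ of size $\lceil n/13\rceil$ avoiding $A_1\cup A_2$. No triple meets all of $A_1$, $A_2$ and $A_3$.
\end{proof}

\section{Concluding remarks}\label{sec:conclusion}

We have found all large orders of Steiner triple systems without almost parallel classes, and shown that systems without parallel classes have algebraic structure. Several questions are left open.

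\begin{itemize}
\item It has long been conjectured (see \cite{BH15,CR99}) that for every $n\equiv3\pmod6$ other than $3$ and $9$, some system of order $n$ has no perfect matching. We expect that this too fails for most orders, but we have not proved it. In the examples of \cite{BH15}, two special vertices each have about half of the group as their positions, and the sum of these two sets only just fails to be the whole group. A solution will probably need inverse theorems for such critical sumsets.

\item Our threshold for $n$ is enormous. Does Theorem~\ref{thm:main} hold for every $n\ge7$ with $n\equiv1\pmod6$? It would also be good to classify the exceptional systems up to isomorphism.

\item Kwan \cite{Kwa20} showed that almost all systems of order $n\equiv3\pmod6$ have $((1+o(1))n/(2e^2))^{n/3}$ perfect matchings. Does the same hold for every system satisfying the hypothesis of Corollary~\ref{cor:holes}? We have also made no attempt to optimise the constant $1/13$.

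\item The proof of Lemma~\ref{lem:suns} uses the fact that a rim splits into two equal halves, each of which leaves the centre free. This is special to triples. Is there a counterpart of Theorem~\ref{thm:absorb} for Steiner systems with larger blocks?
\end{itemize}

\end{document}
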